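\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\be}{BE}
\DeclareMathOperator{\rcd}{RCD}
\DeclareMathOperator{\ch}{Ch}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Ric}{Ric}
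\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[The Geometry Generated by Bochner's Inequality]{On the Geometry Generated by Bochner's Inequality: Markov Diffusions and RCD Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetric conservative diffusion satisfies the Bakry--\'Emery condition $\be(K,N)$ with $N<\infty$ if and only if it is the leafwise Brownian motion of a measurable lamination by $\rcd(K,N)$ spaces. No distance is given in advance, and nothing is assumed about the intrinsic one. An ergodic diffusion with $K>0$ has a single leaf. For $K=0$ and finite mass, each leaf is the product of a Euclidean space and a compact space. The lamination also exists for $N=\infty$ if the mass and the index are finite. The estimate behind this gives a precompactness theorem for weighted manifolds with no hypothesis on the potential.
\end{abstract}

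\maketitle
\tableofcontents

\section{Introduction}

Bochner's inequality
\begin{equation}\label{eq:bochner}
\frac12\Delta\Gamma(f)-\Gamma(f,\Delta f)~\ge~K\,\Gamma(f)+\frac1N(\Delta f)^2
\end{equation}
can be written down for the generator $\Delta$ of any Markov diffusion, with $\Gamma$ its carr\'e du champ. It mentions neither a distance nor a topology. In this paper we determine the symmetric diffusions which satisfy it with a finite $N$. The inequality alone partitions the state space into metric measure spaces with Ricci curvature at least $K$ and dimension at most $N$, and the diffusion is Brownian motion on the pieces.

\bigskip

The {\bf Bakry--\'Emery condition} $\be(K,N)$, which is \eqref{eq:bochner} in weak form, goes back to \cite{BE}. It supports a large theory of functional inequalities on abstract measure spaces \cite{BGL}, including a diameter bound \cite{BL96}. The {\bf Riemannian curvature-dimension condition} $\rcd(K,N)$ grew out of the work of Sturm \cite{Stu} and Lott--Villani \cite{LV} on optimal transport. It starts from a metric space and has much finer geometric consequences. Among them are the splitting theorem \cite{Gig}, rectifiability \cite{MN}, constancy of the dimension \cite{BS} and the L\'evy--Gromov inequality \cite{CMo}.

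Ambrosio, Gigli and Savar\'e \cite{AGS15} connected the two conditions for $N=\infty$. Erbar, Kuwada and Sturm \cite{EKS} did so for finite $N$, as did Ambrosio, Mondino and Savar\'e \cite{AMS}; see also \cite{KZ}. In passing from Bochner's inequality to geometry, these works suppose that a good metric space is already present. The {\bf intrinsic distance}
\[
d(x,y)~=~\sup\{f(x)-f(y)\ :\ \Gamma(f)\le1\}
\]
has to be finite and complete and has to induce a given Polish topology. Balls must have controlled volume, and functions with $\Gamma(f)\le 1$ must have continuous versions; compare \cite[Sec.~5]{EKS}. Ambrosio, Erbar and Savar\'e \cite{AES} admit infinite distances when $N=\infty$. They obtain convexity of the entropy for a dynamic transport distance, but no $\rcd$ space.

\bigskip

These hypotheses cannot simply be deleted. Two closed manifolds glued at a point may satisfy $\be(K,N)$ without being an $\rcd$ space \cite{Hon}. Ergodicity does not help: for irrational $\theta$, the operator $(\partial_1+\theta\partial_2)^2$ on the $2$-torus is ergodic and satisfies $\be(0,1)$, but almost any two points are at infinite distance. In both examples, however, the sets $\{y:d(x,y)<\infty\}$ are manifolds with the expected curvature bound. We call these sets {\bf leaves}.

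We say that a diffusion is an {\bf $\rcd(K,N)$ lamination} if, after a null set is removed, the completion of every leaf carries a measure which makes it an $\rcd(K,N)$ space, and the transition probabilities are the heat kernels of the leaves (Definition~\ref{def:lam}). Diffusions are always symmetric and conservative. Our main result says that the examples above show all that can go wrong.

\begin{introtheorem}[Theorem~\ref{thm:main}]
Let $K\in\R$ and $1\le N<\infty$. A diffusion satisfies $\be(K,N)$ if and only if it is an $\rcd(K,N)$ lamination.
\end{introtheorem}

Thus every theorem on $\rcd(K,N)$ spaces becomes a theorem on abstract diffusions. For instance, by \cite{MN,BS} a diffusion satisfying \eqref{eq:bochner} moves in a locally compact, geodesic, rectifiable space of some integer dimension $n\le N$.

The sign of $K$ restricts the leaves that can occur.

\begin{introtheorem}[Theorem~\ref{thm:single}]
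An ergodic diffusion satisfying $\be(K,N)$, $N<\infty$, is either isomorphic to the heat flow of a single $\rcd(K,N)$ space, or its transition probabilities are singular with respect to the reference measure. If $K>0$, the first alternative holds.
\end{introtheorem}

So in positive curvature the theory of Bakry--\'Emery and the $\rcd$ theory have exactly the same ergodic objects. In particular, the L\'evy--Gromov inequality \cite{CMo} and Obata's rigidity theorem \cite{Ket} hold for every ergodic diffusion with $\be(N-1,N)$, $N>1$.

\begin{introtheorem}[Theorem~\ref{thm:flat}]
If a diffusion on a probability space satisfies $\be(0,N)$, $N<\infty$, then almost every completed leaf has the form $\R^k\times Y$ with $Y$ compact.
\end{introtheorem}

For $N=\infty$, Theorem 1 is false: the Ornstein--Uhlenbeck process on Wiener space leaves its Cameron--Martin coset at once. It remains true, for finite mass, when the {\bf index} \cite{Hin} is finite. This is the largest rank of the matrices $(\Gamma(g_i,g_j))_{ij}$. On a weighted manifold it is the dimension, whatever the weight.

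\begin{introtheorem}[Theorems~\ref{thm:main} and \ref{thm:compact}]
A diffusion of finite index on a probability space satisfies $\be(K,\infty)$ if and only if it is an $\rcd(K,\infty)$ lamination.

The $\rcd(K,\infty)$ spaces of unit mass with index $\le n$ and $\iint d^2\dd m\dd m\le D^2$ form a precompact class for measured Gromov convergence. If $K>0$, the last bound always holds with $D^2=\pi^2n/(4K)$.
\end{introtheorem}

This applies to complete $n$-manifolds with $\Ric+\Hess V\ge K>0$, and hence to all gradient shrinking Ricci solitons. It needs none of the bounds on the potential that are imposed in the Gromov--Hausdorff theory, see e.g.\ \cite{WZ}.

\begin{remark*}
Since leaves are usually null sets, Sobolev calculus cannot be restricted to them directly. Pointwise inequalities between transition kernels can. We therefore express $\be(K,N)$ without gradients, and we recover the gradient on a leaf by enclosing the variance of the kernel between two Lipschitz constants. The dimension is needed only to keep the diffusion inside its leaf.

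The theorems of \cite{AGS15,EKS} are used in the last step and are not reproved. We do not treat non-symmetric or nonlinear heat flows. For $N=\infty$ and infinite index we obtain only a criterion, the finite displacement property of Definition~\ref{def:fd}.
\end{remark*}

\textbf{Organization of the article.} Section~\ref{sec:kernels} translates the curvature and dimension bounds into properties of the transition kernels. In Section~\ref{sec:leaves} we construct the metric measure structure of the leaves. The equivalence is proved in Section~\ref{sec:equiv}, and Section~\ref{sec:appl} contains the applications.

\section{Bochner's inequality and transition kernels}\label{sec:kernels}

\subsection{Diffusions and $\rcd$ spaces}

A \emph{diffusion} consists of a $\sigma$-finite Borel measure $m$ on a Polish space $\Omega$ and a symmetric, strongly local, quasi-regular Dirichlet form $\cE(f)=\int\Gamma(f)\dd m$ on $L^2(m)$ with carr\'e du champ $\Gamma$, whose semigroup satisfies $H_t1=1$. We write $\V$ for its domain and $\Delta$ for its generator, and we extend $\Gamma$ to $\R+\V$ by $\Gamma(c+f)=\Gamma(f)$. The chain rule and the locality of $\Gamma$ will be used freely.

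Quasi-regularity says only that $H_t$ comes from a Markov process. It can be arranged by passing to an isomorphic Dirichlet space \cite{Fuk}, and we need it only to quote \cite{Sav}. The topology of $\Omega$ plays no other role.

For $K\in\R$ and $N\in[1,\infty]$, the condition $\be(K,N)$ requires that
\[
\frac12\int\Delta g\,\Gamma(f)\dd m-\int g\,\Gamma(f,\Delta f)\dd m~\ge~\int g\Big(K\Gamma(f)+\frac1N(\Delta f)^2\Big)\dd m
\]
whenever $f,g\in D(\Delta)$, $\Delta f\in\V$, $g\ge0$ and $g,\Delta g\in L^\infty(m)$. For every diffusion and $f\in L^2(m)$, differentiating $r\mapsto H_r\big((H_{t-r}f)^2\big)$ gives
\begin{equation}\label{eq:var}
V_tf~:=~H_t(f^2)-(H_tf)^2~=~2\int_0^tH_r\Gamma(H_{t-r}f)\dd r\;.
\end{equation}
We set
\[
a_t=\frac{1-e^{-2Kt}}K\;,\qquad b_t=\frac{e^{2Kt}-1}K\;,\qquad \omega_t=\int_0^tb_r^{-1/2}\dd r\;,
\]
with $a_t=b_t=2t$ if $K=0$. Note that $a_t/b_t=e^{-2Kt}$.

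\begin{proposition}[{\cite{BL06}, \cite[Cor.~2.3]{AGS15}, \cite{Sav}}]
The condition $\be(K,N)$ holds if and only if for all $f\in\V$ and $t>0$
\begin{equation}\label{eq:BL}
\Gamma(H_tf)+\frac{a_t}N(\Delta H_tf)^2~\le~e^{-2Kt}H_t\Gamma(f)\;.
\end{equation}
In this case we also have
\begin{gather}
b_t\,\Gamma(H_tf)~\le~V_tf~\le~a_t\,H_t\Gamma(f)\;,\label{eq:PI}\\
\sqrt{\Gamma(H_tf)}~\le~e^{-Kt}H_t\sqrt{\Gamma(f)}\;,\label{eq:L1}
\end{gather}
and the first inequality in \eqref{eq:PI} holds for all $f\in L^2(m)$.
\end{proposition}

Now let $(X,d)$ be a complete separable metric space with a measure $m$ that is finite on balls. Balls $B(x,r)$ are open. We use the asymptotic Lipschitz constant
\[
\lip u(x)=\lim_{r\to0}\Lip(u;B(x,r))
\]
and the Cheeger energy $\ch(u)=\frac12\int|\nabla u|_w^2\dd m$. The latter is lower semicontinuous on $L^2(m)$, and $|\nabla u|_w\le\lip u$ for Lipschitz $u$. By \cite{AGS13,ACM}, for each $u\in D(\ch)$ there are Lipschitz functions $u_j$ with bounded support such that
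\begin{equation}\label{eq:dense}
u_j\to u\quad\text{and}\quad\lip u_j\to|\nabla u|_w\qquad\text{in }L^2(m)\;.
\end{equation}
If $\ch$ is quadratic, then $2\ch$ is a strongly local Dirichlet form with $\Gamma(u)=|\nabla u|_w^2$, see \cite{AGS14,AGMR}. We write $\rcd(K,N)$ for the condition called $\rcd^*(K,N)$ in \cite{EKS}, cf.\ \cite{CMi}.

\begin{theorem}[{\cite{AGS15} for $N=\infty$; \cite{EKS,AMS} for $N<\infty$}]\label{thm:EKS}
Let $(X,d)$ be a complete separable length space. Let $m$ have full support and satisfy $m(B(x,R))\le Ce^{CR^2}$ for some $x$ and $C$ and all $R$. Then $(X,d,m)$ is an $\rcd(K,N)$ space if and only if
\begin{itemize}
\item[(a)] $\ch$ is quadratic and $2\ch$ satisfies $\be(K,N)$, and
\item[(b)] each $u\in D(\ch)$ with $|\nabla u|_w\le1$ has a $1$-Lipschitz version.
\end{itemize}
\end{theorem}

On an $\rcd(K,\infty)$ space the heat kernel is defined at every point $x$. It converges weakly to $\delta_x$ as $t\to0$, and it maps bounded Borel functions to continuous ones \cite{AGS14,AGMR}.

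\subsection{The intrinsic distance and its leaves}

We return to an abstract diffusion and put
\[
\cL~=~\{f\in\R+\V\ :\ f\text{ bounded},\ \Gamma(f)\le1\}\;.
\]
Fix bounded Borel functions $f_1,f_2,\dots$ which form an $L^2$-dense subset of $\cL\cap\V$, and define
\[
d(x,y)~=~\sup_i|f_i(x)-f_i(y)|~\in~[0,\infty]\;.
\]
Call a function \emph{essentially $1$-Lipschitz} if it is $1$-Lipschitz on a conull set. This property survives a.e.\ convergence of sequences, so every $f\in\cL$ has it. In particular, two choices of $(f_i)$ give the same $d$ on a conull set. For $q\in\Q^j$ let
\[
\rho_q~=~\max_{i\le j}|f_i-q_i|~\in~\cL\;.
\]
For every $z\in\Omega$, some sequence of such functions converges pointwise to $d(z,\cdot)$.

From now on, times in transition kernels are positive rationals. Choose Markov kernels $p_t(x,\mathrm dy)$ representing $H_t$. The measures $m(\mathrm dx)p_t(x,\mathrm dy)$ are symmetric. In pointwise statements, $V_tf$ means $p_t(f^2)-(p_tf)^2$.

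Let $\cR$ be a countable ring of sets of finite measure which covers $\Omega$ and generates the Borel $\sigma$-field. Let $\cS$ be the rational span of $\{\one_E:E\in\cR\}$. With respect to any given finite measure, each Borel function with $|u|\le1$ is the a.e.\ limit of functions in $\cS$ bounded by $1$.

A conull Borel set $\Omega_0$ is \emph{admissible} if $p_t(x,\Omega_0)=1$ and $p_sp_t(x,\cdot)=p_{s+t}(x,\cdot)$ for all $x\in\Omega_0$ and all $s,t$. If $m(Z)=0$, then $p_t(x,Z)=0$ for a.e.\ $x$. Iterating this countably often shows that every conull set contains an admissible set. Hence, by \emph{shrinking} $\Omega_0$, we can make countably many a.e.\ statements true everywhere on $\Omega_0$. Likewise we can make countably many essentially $1$-Lipschitz functions $1$-Lipschitz there. The \emph{leaves} of $\Omega_0$ are the sets
\[
L_x~=~\{y\in\Omega_0\ :\ d(x,y)<\infty\}\;,\qquad x\in\Omega_0\;.
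\]

\begin{definition}\label{def:lam}
A diffusion is an \emph{$\rcd(K,N)$ lamination} if there is an admissible set each of whose leaves $L$ has the following properties.
\begin{itemize}
\item[(i)] $(L,d)$ is a separable metric space. We write $\bar L$ for its completion.
\item[(ii)] There is a measure $m_L$ on $L$, with full support, such that $(\bar L,d,m_L)$ is an $\rcd(K,N)$ space.
\item[(iii)] For all $x\in L$ and all $t$, the measure $p_t(x,\cdot)$ is the heat kernel of this space.
\end{itemize}
\end{definition}

Under (i), the metric $d$ and the space $\Omega$ induce the same Borel sets on $L$. Indeed, balls are Borel in $\Omega$. Conversely, the $d$-continuous functions $f_i$ separate the points of the standard Borel space $L$, so they generate its $\sigma$-field.

\subsection{Bochner's inequality without gradients}

For $N<\infty$ put $C_s=\sqrt N/b_{s/2}$ and $c_s=2C_sC_{s/2}^2$. We consider the inequality
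\begin{equation}\label{eq:kernel}
V_h(H_tf)+\frac{2h\,a_t}{N}\left[\Big(\frac{H_{t+h+\eps}f-H_{t+h}f}{\eps}\Big)^2-\eps\,c_{t+h}\right]~\le~e^{-2Kt}H_t(V_hf)\;.
\end{equation}
If $N=\infty$, the second term is omitted.

\begin{lemma}\label{lem:kernel}
A diffusion satisfies $\be(K,N)$ if and only if \eqref{eq:kernel} holds a.e.\ for all rational $t,h,\eps>0$ and all $f\in L^2(m)$ with $|f|\le1$.
\end{lemma}

This is a variant of the semigroup characterizations in \cite[Cor.~2.3]{AGS15}. Its proof does not use quasi-regularity.

\begin{proof}
Assume $\be(K,N)$. By \eqref{eq:var}, \eqref{eq:BL} and Jensen's inequality,
\begin{align*}
V_h(H_tf)~&\le~2\int_0^hH_r\Big[e^{-2Kt}H_t\Gamma(H_{h-r}f)-\frac{a_t}N(\Delta H_{t+h-r}f)^2\Big]\dd r\\
&\le~e^{-2Kt}H_t(V_hf)-\frac{2h\,a_t}N(\Delta H_{t+h}f)^2\;.
\end{align*}
For $N<\infty$, \eqref{eq:BL} and \eqref{eq:PI} give $\|\Delta H_sf\|_\infty\le C_s\|f\|_\infty$, and hence $\|\Delta^2H_sf\|_\infty\le C_{s/2}^2\|f\|_\infty$. Take $s=t+h$. The difference quotient in \eqref{eq:kernel} and $\Delta H_sf$ are both bounded by $C_s$, and they differ by at most $\eps C_{s/2}^2$. This proves \eqref{eq:kernel}.

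Conversely, let $f\in\V$ with $|f|\le1$. In \eqref{eq:kernel} let $\eps\to0$, divide by $2h$ and let $h\to0$. By \eqref{eq:var}, $V_hg/2h\to\Gamma(g)$ in $L^1(m)$ for $g\in\V$. We obtain \eqref{eq:BL} for such $f$ and rational $t$. Scaling, density and continuity give the general case.
\end{proof}

\subsection{Dimension and displacement}

\begin{definition}\label{def:fd}
A diffusion has \emph{finite displacement} if for a.e.\ $x$
\[
p_t\big(x,\{d(x,\cdot)<\infty\}\big)=1\ \text{ for all }t\;,\qquad \sup_tp_t\big(x,B(x,\eps)\big)=1\ \text{ for all }\eps>0\;.
\]
It has \emph{index at most $n$} if, for all $g_1,\dots,g_k\in\V$, the matrix $(\Gamma(g_i,g_j))_{ij}$ has rank at most $n$ a.e.
\end{definition}

\begin{proposition}\label{prop:fd}
A diffusion has finite displacement in each of the following cases.
\begin{itemize}
\item[(i)] It satisfies $\be(K,N)$ with $N<\infty$. Then for a.e.\ $x$
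\[
\int d(x,y)\,p_t(x,\mathrm dy)~\le~\sqrt N\,\omega_t\;.
\]
\item[(ii)] It satisfies $\be(K,\infty)$, has index at most $n$, and $m(\Omega)=1$. Then
\begin{equation}\label{eq:disp}
\iint d(x,y)^2\,p_t(x,\mathrm dy)\,m(\mathrm dx)~\le~n\,\omega_t^2\;.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Since $\omega_t\to0$ as $t\to0$, either estimate implies finite displacement. For the second one, use Fatou's lemma.

(i) For $f\in\cL$, \eqref{eq:BL} gives $(\Delta H_rf)^2\le N/b_r$. Hence $|H_tf-f|\le\sqrt N\omega_t$ a.e. So for a.e.\ $x$ we have $p_t\rho_q(x)\le\rho_q(x)+\sqrt N\omega_t$ simultaneously for all $q$ and $t$. Let $\rho_q\to d(x,\cdot)$ and apply Fatou's lemma.

(ii) Let $(A_\alpha)$ be a finite Borel partition of $\Omega$ and put $u_\alpha=H_r\one_{A_\alpha}$. By \eqref{eq:PI}, almost everywhere and for all rational $(\lambda_\alpha)$,
\[
b_r\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta\Gamma(u_\alpha,u_\beta)~\le~\sum_\alpha\lambda_\alpha^2u_\alpha\;.
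\]
Consider the matrix $\Gamma(u_\alpha,u_\beta)/\sqrt{u_\alpha u_\beta}$, formed with the indices for which $u_\alpha>0$. Its eigenvalues are at most $1/b_r$ and its rank is at most $n$. With the convention $0/0=0$, its trace therefore satisfies
\begin{equation}\label{eq:fisher}
\sum_\alpha\frac{\Gamma(u_\alpha)}{u_\alpha}~\le~\frac n{b_r}\qquad\text{a.e.}
\end{equation}
The idea of bounding the Fisher information one direction at a time comes from Bamler's work on Ricci flow \cite{Bam}; see also \cite{CK}.

Fix $j\in\N$ and $\delta>0$. Choose the partition and points $q_\alpha\in\Q^j$ such that $\rho_\alpha:=\rho_{q_\alpha}\le\delta$ on $A_\alpha$. The function
\[
\Phi(r)=\sum_\alpha\int\rho_\alpha^2\,u_\alpha\dd m=\sum_\alpha\int_{A_\alpha}H_r(\rho_\alpha^2)\dd m
\]
satisfies $\Phi(0)\le\delta^2$. By the Cauchy--Schwarz inequality and \eqref{eq:fisher},
\[
\Phi'(r)~=~-2\sum_\alpha\int\rho_\alpha\Gamma(\rho_\alpha,u_\alpha)\dd m~\le~2\sqrt{\Phi(r)}\sqrt{n/b_r}\;.
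\]
Thus $\sqrt{\Phi(t)}\le\delta+\sqrt n\,\omega_t$. For $x\in A_\alpha$ we have $\max_{i\le j}|f_i(x)-f_i(y)|\le\delta+\rho_\alpha(y)$. Letting $\delta\to0$ and then $j\to\infty$ gives \eqref{eq:disp}.
\end{proof}

\section{The metric measure structure of the leaves}\label{sec:leaves}

Throughout this section the diffusion satisfies $\be(K,\infty)$ and has finite displacement. We choose $\Omega_0$ so that the conditions of Definition~\ref{def:fd} hold at all of its points.

For $E\in\cR$, the function $\one_E$ is an a.e.\ limit of functions $H_t\one_E$. By \eqref{eq:PI} these are multiples of elements of $\cL$. After shrinking $\Omega_0$, points at distance zero therefore belong to the same sets of $\cR$, so $d$ separates the points of $\Omega_0$.

\subsection{Separability and the reversible measure}

We begin with a form of Wang's Harnack inequality \cite{Wan}. Let $\Theta(s)=\sqrt{1-\log s}$ for $s\in(0,1]$, and $\Theta(0)=\infty$. Enumerate the positive rationals as $t_1,t_2,\dots$ and put
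\[
\nu_x~=~\sum_k2^{-k}p_{t_k}(x,\cdot)\;.
\]

\begin{lemma}\label{lem:harnack}
After shrinking $\Omega_0$, for all $x,y\in\Omega_0$, all $t$ and all Borel sets $E$,
\begin{equation}\label{eq:harnack}
\Theta\big(p_t(y,E)\big)~\le~\Theta\big(p_t(x,E)\big)+\frac{d(x,y)}{\sqrt{2b_t}}\;.
\end{equation}
Moreover, the following holds on each leaf $L$.
\begin{itemize}
\item[(i)] For fixed $t$, the measures $p_t(x,\cdot)$, $x\in L$, are mutually equivalent, and $x\mapsto p_t(x,\cdot)$ is Lipschitz in total variation.
\item[(ii)] The measures $\nu_x$, $x\in L$, are mutually equivalent. They are concentrated on $L$ and charge every ball of $L$.
\item[(iii)] $L$ is separable.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E\in\cR$, let $\eps\in(0,1)$ be rational, and put $f=\eps+(1-\eps)\one_E$. By the chain rule, \eqref{eq:L1} and the Cauchy--Schwarz inequality,
\[
H_t(f\log f)-H_tf\log H_tf~=~\int_0^tH_r\Big(\frac{\Gamma(H_{t-r}f)}{H_{t-r}f}\Big)\dd r~\ge~\frac{b_t}2\,\frac{\Gamma(H_tf)}{H_tf}\;.
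\]
As $f\log f\le0$, it follows that $\sqrt{2b_t}\,\Theta(p_tf)\in\cL$. Shrink $\Omega_0$ so that these countably many functions are $1$-Lipschitz. Given $x,y$, approximate an arbitrary Borel set by sets of $\cR$ with respect to $p_t(x,\cdot)+p_t(y,\cdot)$, and then let $\eps\to0$. This gives \eqref{eq:harnack}.

Assertion (i) follows because $\Theta(0)=\infty$ and $\Theta^{-1}$ is Lipschitz on $[1,\infty)$. By finite displacement, $\nu_x$ is concentrated on $L_x$ and charges every ball around $x$. With (i) this gives (ii). Consequently every family of disjoint balls in $L$ is countable, which gives (iii).
\end{proof}

By (i), $p_t(x,\cdot)$ extends continuously to $x\in\bar L$. The extended measures are still absolutely continuous with respect to each $\nu_y$, $y\in L$. For bounded Borel $u$, the functions $p_tu$ and $V_tu$ are Lipschitz on $\bar L$.

By (ii), a further shrinking of $\Omega_0$ either deletes a leaf or replaces it by a dense subset of full measure. So the completions of the surviving leaves do not change.

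Next we need a measure on each leaf. We cannot disintegrate $m$ over the space of leaves, since that space need not be standard. Instead we construct a measure that depends only on the leaf, in the spirit of Connes' transverse functions \cite{Con}.

\begin{proposition}\label{prop:measure}
After shrinking $\Omega_0$, every leaf $L$ carries a measure $m_L$, equivalent to the measures $\nu_x$ for $x\in L$, such that $m_L(\mathrm dx)p_t(x,\mathrm dy)$ is symmetric for all $t$. For each $x\in L$ there is a constant $C$ such that $m_L(B(x,R))\le Ce^{CR^2}$ for all $R$.
\end{proposition}

\begin{proof}
There is a jointly Borel function $\ell$ with values in $(0,\infty)$ such that $\ell(x,y;\cdot)=\mathrm d\nu_x/\mathrm d\nu_y$ whenever $x,y$ lie in the same leaf. To obtain it, take the martingale limit along a generating sequence of finite partitions, and use the value $1$ where this limit does not exist in $(0,\infty)$.

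For $x\in\Omega_0$ define a measure on $\Omega\times\Omega$ by
\[
\Lambda_x(\mathrm do,\mathrm dz)~=~\ell(z,x;o)\,\nu_o(\mathrm dz)\,\nu_x(\mathrm do)\;.
\]
Let $y$ be any point of the same leaf. Write $\nu_o(\mathrm dz)=\ell(o,y;z)\nu_y(\mathrm dz)$ and exchange the order of integration. This gives
\[
\Lambda_x(\mathrm do,\mathrm dz)~=~\ell(o,y;z)\,\nu_z(\mathrm do)\,\nu_y(\mathrm dz)\;.
\]
The right-hand side does not involve $x$. Hence $\Lambda_x$ depends only on the leaf of $x$.

The measure $\Pi(\mathrm dx,\mathrm do)=m(\mathrm dx)\nu_x(\mathrm do)$ is symmetric. Put $m_{o,z}(\mathrm dx)=\ell(z,x;o)\nu_o(\mathrm dx)$. Then
\[
\Pi(\mathrm do,\mathrm dz)\,m_{o,z}(\mathrm dx)\,p_t(x,\mathrm dy)~=~m(\mathrm dx)\,p_t(x,\mathrm dy)\,\Lambda_x(\mathrm do,\mathrm dz)\;.
\]
Since $p_t(x,\cdot)$ is concentrated on $L_x$, the right-hand side is invariant under the exchange of $x$ and $y$.

Multiply by the positive function $\min\{\ell(z,x;o)^{-1},\ell(z,y;o)^{-1}\}$, which is symmetric in $x,y$. For each $(o,z)$ the resulting measure in $(x,y)$ is finite. Testing with the countably many rectangles from $\cR\times\cR$, we find that $m_{o,z}(\mathrm dx)p_t(x,\mathrm dy)$ is symmetric for $\Pi$-a.e.\ $(o,z)$ and all $t$. Thus for a.e.\ $o$ the leaf $L_o$ has a $\sigma$-finite reversible measure equivalent to $\nu_o$. After shrinking $\Omega_0$, every leaf has one.

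Finally, choose $E\subset L$ with $m_L(E)<\infty$ and $p_1(x,E)>0$. Symmetry and \eqref{eq:harnack} yield
\[
m_L(E)=\int p_1(y,E)\,m_L(\mathrm dy)\ge m_L(B(x,R))\,\exp\Big(1-\big(\Theta(p_1(x,E))+R/\sqrt{2b_1}\big)^2\Big).
\]
This is the volume bound.
\end{proof}

\subsection{The local Poincar\'e inequality on a leaf}

\begin{proposition}\label{prop:poincare}
After shrinking $\Omega_0$, every bounded Lipschitz function $u$ on a leaf $L$ satisfies
\begin{equation}\label{eq:P}
V_tu(x)~\le~a_t\,p_t\big((\lip u)^2\big)(x)\qquad\text{for all }x\in L\text{ and all }t\;.
\end{equation}
\end{proposition}

\begin{proof}
Consider the countable family of functions on $\Omega$ of the form
\[
f~=~M\wedge\min_{\alpha\le J}\big[s_\alpha+\lambda_\alpha\rho_{q_\alpha}+\lambda\,(\rho_{q_\alpha}-r)_+\big]\;,
\]
where all parameters are rational and $\lambda_\alpha,\lambda,r>0$. Let $g_f(y)$ be the largest value of $\lambda_\alpha+\lambda\one_{\{\rho_{q_\alpha}(y)\ge r\}}$ among the indices $\alpha$ which attain the inner minimum at $y$. By locality, $\Gamma(f)\le g_f^2$ a.e. By \eqref{eq:PI} we can shrink $\Omega_0$ so that
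\begin{equation}\label{eq:Pf}
V_tf~\le~a_t\,p_t(g_f^2)\qquad\text{everywhere on }\Omega_0
\end{equation}
for all these $f$ and all $t$.

Let $u$ be given, and let $(z_\alpha)$ be a dense sequence in $L$. Fix rationals $r,\eps>0$, $\lambda>2\Lip(u)$ and $M\ge\sup u$. Choose rationals $\lambda_\alpha$ with
\[
\eps~\le~\lambda_\alpha-\Lip(u;B(z_\alpha,2r))~\le~2\eps\;,
\]
and set
\[
v_\alpha~=~u(z_\alpha)+\lambda_\alpha\, d(z_\alpha,\cdot)+\lambda\,\big(d(z_\alpha,\cdot)-r\big)_+\;.
\]
Distinguishing the cases $d(z_\alpha,\cdot)<2r$ and $d(z_\alpha,\cdot)\ge2r$, we see that
\begin{equation}\label{eq:above}
v_\alpha~\ge~u+\eps\,d(z_\alpha,\cdot)\qquad\text{on }L\;.
\end{equation}
Let $w_J=\min_{\alpha\le J}v_\alpha$. Let $g_J(y)$ be the largest value of $\lambda_\alpha+\lambda\one_{\{d(z_\alpha,y)\ge r\}}$ among the $\alpha\le J$ with $v_\alpha(y)=w_J(y)$.

In \eqref{eq:Pf} let $s_\alpha\to u(z_\alpha)$ and $\rho_{q_\alpha}\to d(z_\alpha,\cdot)$. On $L$ we then have $f\to M\wedge w_J$ and $\limsup g_f\le g_J$, with uniform bounds. Since $p_t(x,L)=1$ for $x\in L$, the reverse Fatou lemma gives $V_t(M\wedge w_J)\le a_tp_t(g_J^2)$ on $L$.

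As $J\to\infty$, the functions $w_J$ decrease to $u$. By \eqref{eq:above}, an index attaining the minimum at $y$ satisfies $\eps\, d(z_\alpha,y)\le w_J(y)-u(y)\to0$. Hence
\[
\limsup_{J\to\infty} g_J(y)~\le~\Lip(u;B(y,3r))+2\eps\;.
\]
The $g_J$ are uniformly bounded. Letting $J\to\infty$ and then $r,\eps\to0$ proves \eqref{eq:P}.
\end{proof}

\subsection{The length property}

The usual proof that an intrinsic distance is a length distance \cite{Sto,AGS15} uses test functions built from $d(x,\cdot)$. Here such a function would live on a single leaf, which $m$ does not see. We have to replace $x$ by a Borel set that meets many leaves.

\begin{lemma}\label{lem:global}
Let $u$ be a bounded Borel function on $\Omega_0$ which is Lipschitz on each leaf, with $\lip u\le1$. Then $u$ is essentially $1$-Lipschitz.
\end{lemma}

\begin{proof}
If $u\in L^2(m)$, then \eqref{eq:PI} and \eqref{eq:P} give $b_t\Gamma(H_tu)\le V_tu\le a_t$. So $e^{Kt}H_tu\in\cL$, and we let $t\to0$.

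In general we may assume $u\ge0$. For $E\in\cR$ put $\psi_E=\sqrt{2b_1}\,\Theta(p_1(\cdot,E))$. On each leaf this function is either $1$-Lipschitz or identically $\infty$. Its sublevel sets have finite measure, by Markov's inequality. So the first case applies to the countably many functions $u\wedge(S-\psi_E)_+$ with $S\in\N$ and $E\in\cR$. Given two points in the same leaf, one of these functions agrees with $u$ at both.
\end{proof}

\begin{proposition}\label{prop:length}
After shrinking $\Omega_0$, every $\bar L$ is a length space.
\end{proposition}

\begin{proof}
Suppose $A\subset\Omega_0$ is Borel and open in each leaf. Then $d(\cdot,A)$ is Borel, because $d(y,A)<r$ if and only if $\nu_y(A\cap B(y,r))>0$. By Lemma~\ref{lem:harnack}(i), this applies to the countably many sets
\begin{equation}\label{eq:A}
A~=~\Big\{z\in\Omega_0\ :\ p_t(z,B(z,\eps))>\tfrac34,\ \ p_t(z,E)>\tfrac12\Big\}\;,
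\end{equation}
where $t,\eps>0$ are rational and $E\in\cR$.

We claim that for all $x\in\Omega_0$, rational $\eps>0$ and $R<\infty$, one of these sets satisfies
\begin{equation}\label{eq:isolate}
x\in A\;,\qquad A\cap B(x,R)\subset B(x,2\eps)\;.
\end{equation}
Choose $t$ with $p_t(x,B(x,\eps))>3/4$. Then choose $E\in\cR$ so that $p_t(x,E\triangle B(x,\eps))$ is very small. By \eqref{eq:harnack} we can achieve $p_t(z,E\triangle B(x,\eps))<1/4$ for all $z\in B(x,R)$. In particular $x\in A$. For $z\in A\cap B(x,R)$, the measure $p_t(z,\cdot)$ gives mass more than $1/4$ to $B(x,\eps)$ and more than $3/4$ to $B(z,\eps)$. So these balls meet, and the claim follows.

For $A$ as in \eqref{eq:A}, rational $r>\eps$ and $R\in\N$, define
\[
U=\{d(\cdot,A)<r\}\;,\qquad u=\big(r-\eps-d(\cdot,A)\big)_+-\big(R\wedge d(\cdot,U)\big)\;.
\]
Near any point, one of the two terms vanishes identically. Hence $\lip u\le1$. By Lemma~\ref{lem:global} we can shrink $\Omega_0$ so that all these functions are $1$-Lipschitz. The sets $A$ and $U$ are kept as they were before this shrinking.

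Let $x,y$ be remaining points with $D=d(x,y)\in(0,\infty)$. Take rationals $\eps<D/10$ and $r$ with $|r-D/2|<\eps$. Take an integer $R>3D$ and a set $A$ satisfying \eqref{eq:isolate}. Then
\[
U\cap B(x,2D)~\subset~B(x,r+2\eps)\;,
\]
and in particular $y\notin U$. Therefore
\[
r-\eps+d(y,U)~=~u(x)-u(y)~\le~D\;.
\]
So there is a point $z\in U$ with $d(y,z)<D/2+3\eps$. It lies in $B(x,2D)$, and hence also $d(x,z)<D/2+3\eps$. Thus the complete space $\bar L$ has approximate midpoints, so it is a length space.
\end{proof}

\subsection{The reverse Poincar\'e inequality on a leaf}

\begin{proposition}\label{prop:reverse}
After shrinking $\Omega_0$, every bounded Borel function $u$ on a leaf $L$ satisfies
\begin{equation}\label{eq:RP}
b_t\,(\lip p_tu)^2~\le~V_tu\qquad\text{everywhere on }\bar L\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $f\in\cS$, and put $F=p_tf$ and $G=V_tf/b_t$. By \eqref{eq:PI}, both are multiples of elements of $\cL$, and $\Gamma(F)\le G$ a.e. For rationals $s$ and $c,\eta>0$ with $\eta^2\|\Gamma(G)\|_\infty\le c$, consider
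\[
F'~=~(F-s)_+\wedge\eta\,(c-G)_+\;.
\]
This function vanishes on $\{G\ge c\}$, so $\Gamma(F')\le c$ by locality. Shrink $\Omega_0$ so that each of these countably many functions is $\sqrt c$-Lipschitz. By continuity the same then holds on each $\bar L$.

If $x\in\bar L$ and $G(x)<c$, choose $s$ with $0<F(x)-s<\eta(c-G(x))$. Then $F'=F-s$ near $x$, so $\lip F(x)\le\sqrt c$. This proves \eqref{eq:RP} for $f\in\cS$.

Consequently, along every Lipschitz curve $\gamma:[0,1]\to\bar L$,
\[
|p_tf(\gamma_1)-p_tf(\gamma_0)|~\le~\int_0^1\sqrt{V_tf(\gamma_s)/b_t}\;|\dot\gamma_s|\dd s\;.
\]
Fix $y\in L$, and let $f\in\cS$ converge to $u$ boundedly and $\nu_y$-a.e. Then $p_tf\to p_tu$ and $V_tf\to V_tu$ boundedly at every point of $\bar L$. So the last inequality holds for $u$. Since $V_tu$ is continuous and $\bar L$ is a length space, \eqref{eq:RP} follows.
\end{proof}

\section{Equivalence of $\be(K,N)$ and the lamination property}\label{sec:equiv}

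\begin{theorem}\label{thm:main}
Let $K\in\R$ and $N\in[1,\infty]$. For any diffusion, the following are equivalent:
\begin{itemize}
\item[(i)] It satisfies $\be(K,N)$ and has finite displacement.
\item[(ii)] It is an $\rcd(K,N)$ lamination.
\end{itemize}
Finite displacement can be omitted from {\rm(i)} if $N<\infty$, and also if $m$ is finite and the index is finite.
\end{theorem}

\begin{proof}
The last sentence is Proposition~\ref{prop:fd}.

\medskip
(i)$\Rightarrow$(ii). Choose $\Omega_0$ so that all results of Section~\ref{sec:leaves} hold. By Lemma~\ref{lem:kernel} we may also assume that \eqref{eq:kernel}, written with the kernels $p_t$, holds everywhere on $\Omega_0$ for all $f\in\cS$ with $|f|\le1$.

Fix a leaf $L$. We know that $\bar L$ is a complete separable length space. We also know that $m_L$ has full support and the volume growth required in Theorem~\ref{thm:EKS}. Below, $\|\cdot\|$ is the norm of $L^2(m_L)$ and $\ch$ is the Cheeger energy of $(\bar L,d,m_L)$.

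\emph{Step 1: the kernels define a continuous semigroup on the leaf.} The operators $p_t$ are self-adjoint contractions of $L^2(m_L)$ and obey the semigroup law for rational times. Hence they are nonnegative and $p_t=(p_1)^t$. Moreover,
\begin{equation}\label{eq:intvar}
\int V_tu\dd m_L~=~\|u\|^2-\|p_tu\|^2\;.
\end{equation}
If $u$ is Lipschitz with bounded support, this tends to $0$ as $t\to0$, by \eqref{eq:P}. By the spectral theorem, $u$ is then orthogonal to $\ker p_1$. Such functions are dense, so $p_1$ is injective. Thus $(p_t)$ extends to a strongly continuous semigroup. Its closed quadratic form is
\[
\cE_L(u)~=~\lim_{t\to0}\frac1{2t}\int V_tu\dd m_L~\in~[0,\infty]\;.
\]

\emph{Step 2: this semigroup is the heat flow.} Integrating \eqref{eq:P} gives $\cE_L(u)\le\int(\lip u)^2\dd m_L$ for Lipschitz $u$ with bounded support. By \eqref{eq:dense} and lower semicontinuity, $\cE_L\le2\ch$.

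Conversely, for bounded $u\in L^2(m_L)$ the function $p_tu$ is Lipschitz, and \eqref{eq:RP} gives
\[
2\ch(u)~\le~\liminf_{t\to0}\int(\lip p_tu)^2\dd m_L~\le~\lim_{t\to0}\frac1{b_t}\int V_tu\dd m_L~=~\cE_L(u)\;.
\]
Truncation does not increase $V_tu$, so this extends to all $u\in L^2(m_L)$. Hence $\cE_L=2\ch$. In particular, $\ch$ is quadratic and $(p_t)$ is its heat semigroup.

\emph{Step 3: Bochner's inequality.} Let $f$ be Borel on $L$ with $|f|\le1$. Fix $y\in L$ and approximate $f$ $\nu_y$-a.e.\ by functions in $\cS$ bounded by $1$. Every term of \eqref{eq:kernel} converges at every point of $L$, so \eqref{eq:kernel} holds for $f$ on $L$. By Lemma~\ref{lem:kernel}, applied now on the leaf, $2\ch$ satisfies $\be(K,N)$.

\emph{Step 4: the Sobolev-to-Lipschitz property.} By \eqref{eq:dense}, inequality \eqref{eq:P} implies that
\[
V_tu~\le~a_t\,p_t(|\nabla u|_w^2)\qquad m_L\text{-a.e., for all }u\in D(\ch)\;.
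\]
Let $u\in D(\ch)$ be bounded with $|\nabla u|_w\le1$. Then $V_tu\le a_t$ almost everywhere, and hence everywhere on $\bar L$ by continuity. By \eqref{eq:RP} and the length property, $p_tu$ is $e^{-Kt}$-Lipschitz. Letting $t\to0$ gives a $1$-Lipschitz version of $u$. Unbounded functions are handled by truncation.

By Theorem~\ref{thm:EKS}, $(\bar L,d,m_L)$ is an $\rcd(K,N)$ space. Its heat kernel and $p_t$ both give continuous versions of the heat flow of bounded functions. So they agree at every point.

\medskip
(ii)$\Rightarrow$(i). The heat kernel of a leaf is concentrated on that leaf and tends to $\delta_x$ as $t\to0$. This is finite displacement.

By Theorem~\ref{thm:EKS} and Lemma~\ref{lem:kernel}, inequality \eqref{eq:kernel} holds $m_L$-a.e.\ on each leaf for $f\in L^2(m_L)$ with $|f|\le1$. All its terms are continuous, so it holds everywhere on $L$. By dominated convergence it extends to all Borel $f$ with $|f|\le1$. It therefore holds everywhere on $\Omega_0$, and Lemma~\ref{lem:kernel} gives $\be(K,N)$.
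\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Ergodic diffusions and positive curvature}

A diffusion is \emph{ergodic} if every Borel set $A$ with $H_t\one_A=\one_A$ for all $t$ is null or conull. In an ergodic lamination, every Borel function that is constant on leaves is a.e.\ constant.

\begin{theorem}\label{thm:single}
For an ergodic $\rcd(K,N)$ lamination, $N\in[1,\infty]$, exactly one of the following holds.
\begin{itemize}
\item[(i)] One leaf $L$ is conull, $m$ is a constant multiple of $m_L$, and $\cE$ is twice the Cheeger energy of the $\rcd(K,N)$ space $(\bar L,d,m)$.
\item[(ii)] All leaves are null, and $p_t(x,\cdot)\perp m$ for all $x\in\Omega_0$ and all $t$.
\end{itemize}
If $K>0$, then {\rm(i)} holds.
\end{theorem}

\begin{proof}
On a leaf, the measures $p_1(x,\cdot)$ are mutually equivalent, and their integral with respect to $m_L(\mathrm dx)$ is $m_L$. Hence $p_1(x,\cdot)=k(x,\cdot)m_L$, where $k$ is symmetric and a.e.\ positive.

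If all leaves are null, then (ii) holds because $p_t(x,L_x)=1$. Otherwise some leaf $L$ is conull, by ergodicity. Then $m=\int p_1(x,\cdot)\,m(\mathrm dx)$ has a density $h$ with respect to $m_L$. Symmetry gives $h(x)k(x,y)=h(y)k(x,y)$ a.e., so $h$ is constant. The semigroups of $\cE$ and $2\ch$ coincide, and hence so do the forms.

Now let $K>0$. Then every leaf has finite measure \cite[Part I, Thm.~4.26]{Stu}, and we normalize $m_L(L)=1$. Since $k>0$, only constants are invariant under $p_1$ on the leaf. So $p_t\one_E\to m_L(E)$ in $L^2(m_L)$ as $t\to\infty$. Applying $p_1(x,\cdot)$, we get $p_t(x,E)\to m_{L_x}(E)$ for all $x\in\Omega_0$.

The functions $x\mapsto m_{L_x}(E)$, $E\in\cR$, are therefore Borel and constant on leaves. So they are a.e.\ constant, and the measure $m_{L_x}$ is the same for a.e.\ $x$. It is concentrated on $L_x$, so one leaf is conull.
\end{proof}

\subsection{Nonnegative curvature}

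For Riemannian leaves of foliations, results of the following kind go back to Adams and Freire \cite{AF}.

\begin{theorem}\label{thm:flat}
Let $m(\Omega)=1$ and assume $\be(0,N)$ with $N<\infty$. Then for a.e.\ $x$ the space $\bar L_x$ is isomorphic to $\R^k\times Y$, where $k\le N$ and $Y$ is a point or a compact $\rcd(0,N-k)$ space.
\end{theorem}

\begin{proof}
Let $\mathscr M$ be the space of pointed proper metric spaces, with the pointed Gromov--Hausdorff topology. The map $x\mapsto(\bar L_x,x)\in\mathscr M$ is Borel. Indeed, independent samples from $\nu_x$ are almost surely dense in $L_x$. So for bounded continuous $\phi$ on $\mathscr M$,
\[
\phi(\bar L_x,x)~=~\lim_{j\to\infty}\int\phi\big(\{x,y_1,\dots,y_j\},x\big)\dd\nu_x^{\otimes j}(y)\;.
\]

For $k\ge 0$ and $R\ge0$, let $E_{k,R}$ be the set of $x$ such that $(\bar L_x,x)$ is isometric to some $(\R^k\times Y,(0,y))$, where $y$ is the midpoint of a segment of length $2R$ in $Y$. This is a closed condition in $\mathscr M$, so $E_{k,R}$ is Borel.

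By Gigli's splitting theorem \cite{Gig}, an $\rcd(0,N)$ space containing a line splits along it as a metric measure space, and the other factor is a point or an $\rcd(0,N-1)$ space. Hence the sets $S_k=E_{k,0}\setminus E_{k+1,0}$, $0\le k\le N$, are unions of leaves and partition $\Omega_0$. If $x\in E_{k,R}$ for all $R$, then a limit of the corresponding factors $Y$ contains a line, so $x\in E_{k+1,0}$. Since $m$ is finite,
\[
m(S_k\cap E_{k,R})\to0\qquad\text{as }R\to\infty\;.
\]
By symmetry, $\int_{S_k}p_t(x,E_{k,R})\,m(\mathrm dx)=m(S_k\cap E_{k,R})$. Fatou's lemma therefore gives
\begin{equation}\label{eq:zero}
\inf_R\ \liminf_{t\to\infty}p_t(x,E_{k,R})=0\qquad\text{for a.e.\ }x\in S_k\;.
\end{equation}

Let $x\in S_k$, write $(\bar L_x,x)=(\R^k\times Y,(0,y))$, and suppose that $Y$ is not compact. For $r=\sqrt t\ge4R$ choose $y'\in Y$ with $d(y,y')=r$. Let $Z$ be the set of midpoints of segments from $y$ to $B(y',r/2)$. Then $Z\subset B(y,r)$ and $(\R^k\times Z)\cap L_x\subset E_{k,R}$. The Brunn--Minkowski and Bishop--Gromov inequalities \cite{Stu} give
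\[
m_Y(Z)~\ge~2^{-N}m_Y(B(y',r/2))~\ge~8^{-N}m_Y(B(y,r))\;.
\]
On $B(x,2r)$, the heat kernel density at time $t$ is at least $c(N)/m_L(B(x,r))$, see \cite{JLZ}. Thus $p_t(x,E_{k,R})\ge c'(N)>0$ for all $R$ and all $t\ge16R^2$. By \eqref{eq:zero}, this happens only for a null set of $x$.
\end{proof}

\subsection{Precompactness under a bound on the index}

A sequence of metric probability spaces converges in the \emph{measured Gromov} sense if the spaces and their limit embed isometrically into one metric space so that the measures converge weakly. By \cite{GPW}, a family is precompact if the laws of $d$ under $m\otimes m$ are tight and, for every $\eps>0$,
\begin{equation}\label{eq:GPW}
m\big(\{x\ :\ m(B(x,\eps))\le\delta\}\big)\to0\qquad\text{as }\delta\to0\;,
\end{equation}
uniformly over the family. Limits of $\rcd(K,\infty)$ spaces are $\rcd(K,\infty)$ spaces \cite{GMS}.

\begin{theorem}\label{thm:compact}
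The class of $\rcd(K,\infty)$ spaces $(X,d,m)$ with $m(X)=1$, index at most $n$ and $\iint d^2\dd m\dd m\le D^2$ is precompact for measured Gromov convergence.

If $K>0$, every $\rcd(K,\infty)$ space of unit mass and index at most $n$ satisfies
\begin{equation}\label{eq:myers}
\iint d^2\dd m\dd m~\le~\frac{\pi^2n}{4K}\;.
\end{equation}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:EKS}(b), the intrinsic distance of $2\ch$ agrees with $d$ on a conull set. So \eqref{eq:disp} applies to $\Pi_t=m(\mathrm dx)p_t(x,\mathrm dy)$. As $t\to\infty$ we have $\Pi_t\to m\otimes m$ weakly. If $K>0$, then $\omega_t\to\pi/(2\sqrt K)$. This proves \eqref{eq:myers}.

We turn to precompactness. Write $\ent(\cdot|\cdot)$ for relative entropy. The log-Harnack inequality \cite{AGS15} states that
\[
\ent\big(p_1(x,\cdot)\,|\,p_1(y,\cdot)\big)~\le~\frac{d(x,y)^2}{2b_1}\;.
\]
By convexity it gives $\ent(\Pi_1|m\otimes m)\le D^2/(2b_1)$.

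For a finite partition $(A_\alpha)$ into sets of positive measure, put
\[
S(t)~=~\sum_\alpha\int H_t\one_{A_\alpha}\log\frac{H_t\one_{A_\alpha}}{m(A_\alpha)}\dd m\;.
\]
The derivative $-S'(r)$ is the integral of the left-hand side of \eqref{eq:fisher}, so it is at most $n/b_r$. Along a refining sequence of partitions which generates the Borel sets, $S(t)$ increases to $\ent(\Pi_t|m\otimes m)$. Hence for $t\le1$
\[
\ent(\Pi_t|m\otimes m)~\le~I_t~:=~\frac{D^2}{2b_1}+n\int_t^1\frac{\mathrm dr}{b_r}\;.
\]

Let $Z$ be the set in \eqref{eq:GPW}, and let $E=\{(x,y):x\in Z,\ d(x,y)<\eps\}$. Then $(m\otimes m)(E)\le\delta$, so $\Pi_t(E)\log(1/\delta)\le I_t+\log2$. Together with \eqref{eq:disp}, this gives
\[
m(Z)~\le~\frac{n\,\omega_t^2}{\eps^2}+\frac{I_t+\log2}{\log(1/\delta)}\;.
\]
Choosing first $t$ and then $\delta$ small proves \eqref{eq:GPW}, uniformly over the class. The laws of $d$ are tight because of the bound $D^2$.
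\end{proof}

The round $n$-sphere with $\Ric=K$ has mean distance $\frac\pi2\sqrt{(n-1)/K}$. So \eqref{eq:myers} is optimal up to the factor $n/(n-1)$. By Theorems~\ref{thm:main} and \ref{thm:single}, for $K>0$ the precompact class contains every ergodic $\be(K,\infty)$ diffusion of index at most $n$ on a probability space.

\end{document}
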